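# Pencils of genus one curves with rational singular fibres, and sums of rational unit vectors

Claude

*Autonomous unpublished manuscript*

## Introduction

Swinnerton-Dyer's descent-fibration method proves the Hasse principle for certain pencils of curves of genus one, among them elliptic K3 surfaces (see [SD 95], [CSS 98], [W 07]). The case where the Jacobian has one rational point of order 2 is treated in [BS 01] and [CT 01]. These theorems assume two conjectures: Schinzel's hypothesis, and the finiteness of Tate–Shafarevich groups. The first one can be avoided for certain Kummer surfaces [SS 05], where the curves involved are twists of fixed ones.

For pencils of conics over $\mathbf Q$ whose singular fibres lie over rational points, Schinzel's hypothesis was removed by methods of additive combinatorics (see [BMS 14] and [HSW 14]). The present paper does the same for pencils of genus one curves of the kind studied in [BS 01]. We consider semistable pencils with rational singular fibres, as well as fibre products of such pencils. In §2 we attach two groups $\mathcal D$ and $\mathcal D'$ to each pencil. As in the earlier work, we impose a Condition (D), which says that these groups are as small as possible. We then prove that *there is a rational point if and only if there is no vertical Brauer–Manin obstruction* (cf. Theorem 5.2.1).

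Finiteness of Tate–Shafarevich groups is only needed in Selmer corank at most one. There it is supplied by the 2-converse theorem of the recent preprint [OAI 26a], which we use once, in Lemma 1.3.4. The other results we use are published.

The theorem of Green, Tao and Ziegler yields prime values of linear forms in *two* variables, and reciprocity does not determine the Legendre symbols between these primes. The usual way of keeping track of the Selmer groups therefore breaks down. We choose two sets of auxiliary primes for which the descent is block triangular, so that the unknown symbols play no role (cf. §4). Killing Selmer classes with auxiliary primes is Swinnerton-Dyer's idea. Descent has been combined with linear patterns of primes for pencils of affine conics [Hz 19], and for abelian varieties with a point known in advance ([KP 24], [ABHS 25]). The 2-converse theorem is combined with Selmer computations in [OAI 26b].

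Applications are given in §6. Let $R$ be the ring of rational numbers whose denominator is a product of primes $\equiv 1 \pmod 4$. We show that *for $n\ge 13$, a vector $(x,y)\in\mathbf Q^2$ is a sum of $n$ rational unit vectors if and only if $x^2+y^2\le n^2$, $x,y\in R$ and $x+y\equiv n \pmod{2R}$* (cf. Theorem 6.2.1). This determines the metric of the unit distance graph of $\mathbf Q^2$, except at short distances. We also show that *for $n\ge4$, the sums of $n$ values of $(1-m^2)/(1+m^2)$, $m\in\mathbf P^1(\mathbf Q)$, are exactly the elements of $R\cap[-n,n]$* (cf. Theorem 6.1.3). Im and Larsen [IL 20] determined the rational functions of degree 2 for which every rational number is a bounded sum of values. This function fails for local reasons, and our result says that there are no others. The section ends with a family of K3 surfaces.

Pencils with irrational singular fibres are not covered. We also leave open the sums of three values of the above function, and the sums of $n$ unit vectors for $3\le n\le 12$.

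## §1. Notation and known results

### 1.1. Symbols

Hilbert symbols $(a,b)_v$ and Legendre symbols $[a/p]$ are written additively, with values in $\mathbf F_2$. We use the same letter for an element and its square class.

Let $S$ be a finite set of places of $\mathbf Q$ containing $2$ and $\infty$. Set

$$\mathbf Q_S=\prod_{v\in S}\mathbf Q_v^\times/\mathbf Q_v^{\times2},\qquad \langle x,y\rangle=\sum_{v\in S}(x_v,y_v)_v .$$

This pairing is non-degenerate. An $S$-unit that is trivial in $\mathbf Q_S$ is a square, as one sees from its sign and valuations.

**Lemma 1.1.1.** *Let $x\in\mathbf Q_S$, let $\Lambda$ be a finite set of primes outside $S$, and let $y\in\mathbf F_2^\Lambda$. For infinitely many primes $r$, there is an $S$-unit $e$ such that $\pi=er$ has class $x$ in $\mathbf Q_S$ and $[\pi/\ell]=y_\ell$ for all $\ell\in\Lambda$. We then have $[\delta/r]=\langle x,\delta\rangle$ for every $S$-unit $\delta$.*

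**Proof.** Take $e$ with the sign of $x$, and with the same valuations modulo 2. What remains are congruence conditions on $r$, so Dirichlet's theorem applies. The last statement is the product formula for $(\pi,\delta)$.

### 1.2. Descent via a 2-isogeny

Let $F$ be a field of characteristic 0. Let $A,B\in F$, set $B'=A^2-4B$, and assume that $BB'\ne0$. The elliptic curves

$$E: y^2=x(x^2+Ax+B),\qquad E': y^2=x(x^2-2Ax+B')$$

are related by dual isogenies $\varphi:E\to E'$ and $\varphi':E'\to E$ of degree 2. There is a homomorphism $\alpha:E(F)\to F^\times/F^{\times2}$ with kernel $\varphi'E'(F)$, given by $\alpha(x,y)=x$ if $x\neq0$ and by $\alpha(0,0)=B$. We define $\alpha'$ on $E'(F)$ in the same way. For $D\in F^\times$, the smooth projective model of

$$w^2=Dm^4+Am^2+B/D \tag{1}$$

has an $F$-point if and only if $D\in\alpha(E(F))$ (cf. [Si 09], X.4).

For $F=\mathbf Q_v$, set $W_v=\alpha(E(\mathbf Q_v))$ and $W'_v=\alpha'(E'(\mathbf Q_v))$. By local duality, these groups are orthogonal complements for the Hilbert symbol (cf. [Ca 65]). They are locally constant functions of $(A,B)$. Indeed, neither group can shrink under a small perturbation, by the implicit function theorem, and the product of their orders is fixed.

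For $F=\mathbf Q$, let $\mathrm{Sel}$ be the group of classes in $\mathbf Q^\times/\mathbf Q^{\times2}$ that lie in $W_v$ for all $v$, and define $\mathrm{Sel}'$ using the $W'_v$. We have

$$\mathrm{Sel}/\alpha(E(\mathbf Q))\simeq \text{Ш}(E')[\varphi'],\qquad \mathrm{Sel}'/\alpha'(E'(\mathbf Q))\simeq \text{Ш}(E)[\varphi].$$

**Lemma 1.2.1.** *Let $p$ be odd, let $A\in\mathbf Z_p$ and $B\in\mathbf Z_p^\times$.*

(i) *The group $W_p$ consists of unit classes. Hence $W'_p$ contains all unit classes.*

(ii) *Suppose that $p$ divides $B'$, and that $v_p(B')$ is odd or $-2A$ is a square. Then $W_p=1$.*

*The same statements hold with $(W_p,W'_p,B,B',-2A)$ replaced by $(W'_p,W_p,B',B,A)$.*

**Proof.** Let $(x,y)\in E(\mathbf Q_p)$ with $x\ne0$. The element $x^2+Ax+B$ is a unit if $v_p(x)>0$, and a non-zero square if $v_p(x)<0$. Thus $v_p(x)$ is even, which gives (i).

In case (ii), $A$ is a unit and $B$ is a square. If $v_p(x+A/2)\le0$, then $x^2+Ax+B=(x+A/2)^2-B'/4$ is a non-zero square, and so is $x$. Otherwise $x$ has the class of $-2A$. Therefore $W_p$ is contained in the group generated by $-2A$. If $v_p(B')$ is odd, then $B'\in W'_p$ is not orthogonal to the non-square unit class, so again $W_p=1$.

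The last assertion follows by applying this to $E'$.

### 1.3. Three theorems

**Theorem 1.3.1** (Green, Tao, Ziegler). *Let $\psi_1,\dots,\psi_N:\mathbf Z^2\to\mathbf Z$ be affine-linear maps whose linear parts are pairwise non-proportional. Assume that no prime divides all values of $\psi_1\cdots\psi_N$. Let $K\subset\mathbf R^2$ be a non-empty open convex cone on which the linear parts are positive. Then for infinitely many $\xi\in K\cap\mathbf Z^2$, all the $\psi_j(\xi)$ are prime.*

**Proof.** This is [GT 10], Corollary 1.9, whose hypotheses are established in [GT 12] and [GTZ 12].

**Theorem 1.3.2** (Harari's formal lemma). *Let $X$ be a smooth, projective, geometrically integral variety over $\mathbf Q$. Let $X^0$ be a dense open subset, and let $\mathcal B\subset\mathrm{Br}(X^0)$ be a finite subgroup. Let $(M_v)\in\prod_vX^0(\mathbf Q_v)$ be orthogonal to $\mathcal B\cap\mathrm{Br}(X)$, and let $S_0$ be a finite set of places. Then there are a finite set $S\supset S_0$ and points $M'_v\in X^0(\mathbf Q_v)$, $v\in S$, with $M'_v=M_v$ for $v\in S_0$, such that $\sum_{v\in S}\mathrm{inv}_v\,\beta(M'_v)=0$ for all $\beta\in\mathcal B$.*

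**Proof.** See [H 94], Corollaire 2.6.1.

**Theorem 1.3.3** (2-converse). *Let $E$ be an elliptic curve over $\mathbf Q$ with a rational point of order 2. If its $2^\infty$-Selmer group has corank 0 or 1, then $\text{Ш}(E)$ is finite.*

**Proof.** This is part of the main theorem of [OAI 26a].

**Lemma 1.3.4.** *In the notation of 1.2, let $F=\mathbf Q$ and $D\in\mathrm{Sel}$. Suppose that $\mathrm{Sel}$ is generated by $D$ and $\alpha(E(\mathbf Q)_{\rm tors})$, and that $\mathrm{Sel}'=\alpha'(E'(\mathbf Q)_{\rm tors})$. Then the curve (1) has a rational point.*

**Proof.** Assume that it has none. Then $\text{Ш}(E')[\varphi']$ has order 2 and $\text{Ш}(E)[\varphi]=0$, hence $\text{Ш}(E')[2]$ has order 2.

Moreover, $\alpha$ and $\alpha'$ take all their values on torsion points. Thus $\varphi$ and $\varphi'$ are surjective on rational points modulo torsion, and so is multiplication by 2. The rank is therefore 0, and the $2^\infty$-Selmer corank of $E'$ is at most 1.

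By Theorem 1.3.3 the group $\text{Ш}(E')$ is finite. It then carries a non-degenerate alternating pairing [Ca 62], so $\text{Ш}(E')[2]$ has even dimension. This is a contradiction.

## §2. The pencils and Condition (D)

### 2.1. The pencils

For $i=1,\dots,h$, let $A_i,B_i,D_i$ be non-zero binary forms over $\mathbf Q$ in $t=(a,b)$. We assume that $\deg A_i$ is even and positive, that $\deg B_i=2\deg A_i$, and that $D_i$ has even degree and divides $B_i$. Set $B'_i=A_i^2-4B_i$. The following hypotheses are in force until the end of §5.

(a) The forms $B_i$ and $B'_i$ are coprime, and each is a product of linear forms over $\mathbf Q$.

(b) If $j\neq i$, then $B_i$ is coprime to $B_jB'_j$.

For a single pencil, (b) is empty. The forms $B'_i$ and $B'_j$ are allowed to have common factors.

Let $I_i$ and $J_i$ be the sets of zeros in $\mathbf P^1(\mathbf Q)$ of $B_i$ and $B'_i$. They are non-empty. Let $\Sigma$ be the union of all of them. For $P\in\Sigma$, we fix a primitive vector of $\mathbf Z^2$ representing it, also written $P$, and a primitive integral linear form $L_P$ vanishing at $P$.

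If $t$ is not a zero of any $L_P$, then the values $A_i(t),B_i(t),D_i(t)$ define elliptic curves $E_{i,t}$, $E'_{i,t}$ and a curve $C_{i,t}$ as in (1). Up to isomorphism they only depend on $\tau=a/b$. Taking $t=(\tau,1)$ with $\tau$ a variable, we obtain curves $E_i,E'_i,C_i$ over $\mathbf Q(\tau)$. Let $T_i$ and $T'_i$ be the torsion subgroups of $E_i(\mathbf Q(\tau))$ and $E'_i(\mathbf Q(\tau))$.

### 2.2. The groups $\mathcal D_i$ and $\mathcal D'_i$

For $P\in I_i\cup J_i$, define $\sigma_i(P)\in\mathbf Q^\times/\mathbf Q^{\times2}$ by

$$\sigma_i(P)=\begin{cases}1&\text{if $B_iB'_i$ vanishes to odd order at $P$,}\\ A_i(P)&\text{if this order is even and $P\in I_i$,}\\ -2A_i(P)&\text{if this order is even and $P\in J_i$.}\end{cases}$$

If $P\in I_i$, let $\Delta_P$ be the group generated by $\sigma_i(P)$. For the other $P\in\Sigma$, let $\Delta_P$ be generated by the classes $\sigma_i(P)$ and $D_i(P)$, for all $i$ with $P\in J_i$.

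We consider forms $c=c_0\prod L_P^{n_P}$ with $c_0\in\mathbf Q^\times$, modulo squares. If $c$ has even degree, we identify it with the class of $c(\tau,1)$ in $\mathbf Q(\tau)^\times/\mathbf Q(\tau)^{\times2}$.

**Definition 2.2.1.** Let $\mathcal D_i$ be the group of classes $c=c_0\prod_{P\in I_i}L_P^{n_P}$ of even degree such that $c(Q)\in\Delta_Q$ for all $Q\in J_i$. Let $\mathcal D'_i$ be the group of classes $c=c_0\prod_{Q\in J_i}L_Q^{n_Q}$ of even degree such that $c(P)\in\Delta_P$ for all $P\in I_i$.

**Definition 2.2.2.** *Condition* (D) holds if, for all $i$, the group $\mathcal D_i$ is contained in the group generated by $D_i$ and $\alpha(T_i)$, and $\mathcal D'_i$ is contained in $\alpha'(T'_i)$.

The maps $\alpha$ and $\alpha'$ commute with specialization outside $\Sigma$, because they classify the fibres of isogenies that are étale there. In particular, an element of $\alpha(T_i)$ is of the form $c=c_0\prod L_P^{n_P}$, and $c(t)$ is the image under $\alpha$ of a torsion point of $E_{i,t}$. The same holds for $\alpha'(T'_i)$.

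## §3. Local conditions

### 3.1. Primes outside a finite set

A finite set of places $S$ is called *large* if the following conditions hold:

- $S$ contains $\infty$, $2$ and all primes $p\le|\Sigma|$.
- The $A_i$ have $S$-integral coefficients.
- Each of $B_i,B'_i,D_i$ is an $S$-unit times a product of forms $L_P$.
- $L_Q(P)$ is an $S$-unit whenever $P\ne Q$.

The groups $\Delta_P$ then consist of classes of $S$-units.

Let $S$ be large, let $p\notin S$, and let $t\in\mathbf Z_p^2$ be primitive. We say that $t$ is *good* at $p$ if all the $L_P(t)$ are units. We say that $t$ *meets* $P$ at $p$ if $v_p(L_P(t))=1$ and all elements of $\Delta_P$ are squares modulo $p$.

**Lemma 3.1.1.** *Assume that $t$ is good at $p$, or meets a point of $\Sigma$ at $p$. Let $W_p$, $W'_p$ be the groups attached to $E_{i,t}$.*

(i) *If $t$ meets a point of $I_i$, then $W'_p=1$.*

(ii) *If $t$ meets a point of $J_i$, then $W_p=1$.*

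(iii) *In the other cases, $W_p$ and $W'_p$ are equal to the group of unit classes.*

*In all cases we have $D_i(t)\in W_p$.*

**Proof.** If $t$ meets $P$, then $t\equiv\lambda P\pmod p$ for a unit $\lambda$, and $L_Q(t)$ is a unit for $Q\ne P$. The valuations of $B_i(t)$ and $B'_i(t)$ are the orders of vanishing of these forms at $P$. The values at $t$ and at $P$ of a form of even degree agree modulo $p$, up to the square of a unit. Hence (i), (ii) and (iii) follow from Lemma 1.2.1.

In case (i) the group $W_p$ contains every class. In case (ii) the element $D_i(t)$ is a square, since $D_i(P)\in\Delta_P$. In case (iii) it is a unit.

### 3.2. Local data

**Definition 3.2.1.** A *local datum* consists of a large set $S$ and a family $t_S=(t_v)_{v\in S}$, with $t_v\in\mathbf Q_v^2$ and all $L_P(t_v)\ne0$, such that

(L1) $C_{i,t_v}(\mathbf Q_v)\neq\emptyset$ for all $i$ and all $v\in S$;

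(L2) $\langle\delta,L_P(t_S)\rangle=0$ for all $P\in\Sigma$ and all $\delta\in\Delta_P$.

We say that $t\in\mathbf Q^2$ is *close* to $t_S$ if it is close to $t_p$ for the primes $p\in S$, and if $t/|t|$ is close to $t_\infty/|t_\infty|$.

## §4. The Selmer groups

In this section we assume Condition (D) and fix a local datum $(S,t_S)$.

### 4.1. Statement

**Proposition 4.1.1.** *There exists $t\in\mathbf Q^2$, arbitrarily close to $t_S$, with the following properties.*

(i) *For each $P\in\Sigma$ there is a prime $q_P\notin S$ at which $L_P(t)$ has valuation 1 and the other $L_Q(t)$ are units.*

(ii) *For each $i$, the Selmer groups attached to $E_{i,t}$ satisfy*

$$D_i(t)\in\mathrm{Sel},\qquad \mathrm{Sel}\subset\{c(t)\mid c\in\mathcal D_i\},\qquad \mathrm{Sel}'\subset\{c(t)\mid c\in\mathcal D'_i\}.$$

The proof takes up the rest of the section. We first choose finitely many *auxiliary primes* $p\notin S$, all distinct. Each comes with a vector $t_p\in\mathbf Z_p^2$ that meets a point of $\Sigma$ at $p$. We say that $p$ is *attached* to that point.

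### 4.2. Auxiliary primes attached to the sets $J_i$

Let $V_i$ be the finite group of classes $c_0\prod_{P\in I_i}L_P^{n_P}$, of any degree, with $c_0$ an $S$-unit. For each $i$ and each $c\in V_i$ not in $\mathcal D_i$, we choose a prime $\ell$ and a vector $t_\ell$ meeting a point $Q\in J_i$, in such a way that $[c(t_\ell)/\ell]=1$.

This is possible. If $\deg c$ is even, there is $Q\in J_i$ with $c(Q)\notin\Delta_Q$. By Chebotarev's theorem we can take $\ell$ modulo which the elements of $\Delta_Q$ are squares and $c(Q)$ is not. If $\deg c$ is odd, take any $Q\in J_i$, and $\ell$ modulo which the elements of $\Delta_Q$ are squares. Then take $t_\ell\equiv\lambda Q$, with $\lambda c(Q)$ a non-square.

Once these choices are made for all indices, let $\Lambda_i$ be the set of all chosen primes that are attached to a point of $J_i$. The homomorphism

$$\rho_i:V_i\to\mathbf F_2^{\Lambda_i},\qquad c\mapsto\big([c(t_\ell)/\ell]\big)_{\ell\in\Lambda_i},$$

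has its kernel contained in $\mathcal D_i$. Let $Z_i$ be a complement of its image.

### 4.3. Auxiliary primes attached to the sets $I_i$

Fix $i$. Let $W$ and $W'$ be the subgroups $\prod_{v\in S}W_v$ and $\prod_{v\in S}W'_v$ of $\mathbf Q_S$, where $W_v$ and $W'_v$ are attached to $E_{i,t_v}$. Set

$$H_i=(\mathbf Q_S/W)\times\mathbf F_2^{J_i}.$$

A *type* is a triple $(P,x,\varepsilon)$ with $P\in I_i$, $x\in\mathbf Q_S$, $\varepsilon\in\mathbf F_2$ and $\langle x,\sigma_i(P)\rangle=0$. To a type we associate the vector

$$\eta(P,x,\varepsilon)=\Big(x \bmod W,\ \big(\langle x,\,L_Q(t_S)L_Q(P)\rangle+\varepsilon\big)_{Q\in J_i}\Big)\in H_i .$$

Given a type and an element $y\in\mathbf F_2^{\Lambda_i}$, Lemma 1.1.1 provides a new prime $r$ and an element $\pi=er$ of class $x$, with $[\pi/\ell]=y_\ell$ for $\ell\in\Lambda_i$. By the same lemma, $\sigma_i(P)$ is a square modulo $r$. We can therefore choose $t_r$ meeting $P$, with $t_r\equiv\lambda P \pmod r$ and $[\lambda/r]=\varepsilon$. We use this construction twice.

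*First family.* Choose types whose vectors $\eta$ form a basis of the subspace of $H_i$ spanned by the vectors of all types. For each chosen type, construct one element $\pi$, with $y=0$.

*Second family.* For each $y$ in a basis of $Z_i$, construct one element $\pi$, of type $(P,1,0)$ for some $P\in I_i$.

This is done for every $i$. By hypothesis (b), the primes $r$ chosen for the index $i$ are not attached to a point of $I_j\cup J_j$ if $j\ne i$.

### 4.4. Choice of $t$

Let $S'$ be the union of $S$ and all auxiliary primes. As in [HSW 14], we now apply Theorem 1.3.1 to $S'$-integers.

Let $t_0$ be a vector with $S'$-integral coordinates that is very close to $t_p$ for all primes $p\in S'$. Let $M$ be a high power of the product of these primes. For $\xi\in\mathbf Z^2$, write

$$t=t_0+M\xi,\qquad L_P(t)=u_P\,\psi_P(\xi),$$

where $u_P$ is the $S'$-unit having the sign of $L_P(t_\infty)$, and the valuation of $L_P(t_p)$ at each prime $p\in S'$.

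The affine-linear maps $\psi_P$ have integral coefficients, and their values are prime to $S'$. If $p\notin S'$, then $t$ takes all values modulo $p$, and $p>|\Sigma|$. Hence $p$ does not divide all values of $\prod\psi_P$. Let $K$ be a narrow cone near the direction of $t_\infty$, such that no two of the linear parts of the $\psi_P$ agree at a non-zero point of its closure.

Theorem 1.3.1 gives arbitrarily large $\xi\in K$ for which the $q_P=\psi_P(\xi)$ are distinct primes. The vector $t$ is then as close as we wish to $t_S$, and to $t_p$ at the auxiliary primes. We may assume that at every $v\in S'$, the groups $W_v,W'_v$ and the classes of the $L_P$ are the same for $t$ as for $t_v$. Property (i) holds.

Let $\delta\in\Delta_P$, and apply the product formula to $(\delta,L_P(t))$. The places of $S$ contribute 0, by (L2). At the auxiliary primes attached to $P$, the element $\delta$ is a square. At the remaining primes other than $q_P$, both entries are units. Hence $[\delta/q_P]=0$, and $t$ meets $P$ at $q_P$.

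Consequently Lemma 3.1.1 applies at every prime outside $S$. Together with (L1), it shows that $D_i(t)\in\mathrm{Sel}$. By Condition (D), it follows that

$$c(t)\in\mathrm{Sel}\ \text{ for } c\in\mathcal D_i,\qquad c(t)\in\mathrm{Sel}'\ \text{ for } c\in\mathcal D'_i. \tag{2}$$

### 4.5. The group $\mathrm{Sel}$

Fix $i$. For $P\in\Sigma$, let $\Omega_P$ be the set formed by $q_P$ and the auxiliary primes attached to $P$. Thus $L_P(t)$ is an $S$-unit times the product of the primes in $\Omega_P$.

Let $U\subset\mathbf Q^\times/\mathbf Q^{\times2}$ be generated by the $S$-units and the sets $\Omega_P$ for $P\in I_i$. By Lemma 3.1.1 we have $\mathrm{Sel}\subset U$. Every element of $U$ can be written as

$$u=c(t)\,\pi'\,\pi'',$$

where $c\in V_i$, and where $\pi'$ and $\pi''$ are products of distinct members of the first and of the second family.

Define homomorphisms $\theta:U\to H_i$ and $\rho:U\to\mathbf F_2^{\Lambda_i}$ by

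$$\theta(u)=\Big(u\bmod W,\ \Big(\sum_{p\in\Omega_Q}[u/p]\Big)_{Q\in J_i}\Big),\qquad \rho(u)=\big([u/\ell]\big)_{\ell\in\Lambda_i}.$$

Both vanish on $\mathrm{Sel}$, by Lemma 3.1.1 (ii). We have $\rho(c(t))=\rho_i(c)$. Moreover, $\rho$ vanishes on the first family and maps the second family to a basis of $Z_i$. In particular $\rho$ is surjective.

**Lemma 4.5.1.** *If $\pi$ is constructed from the type $(P,x,\varepsilon)$, then $\theta(\pi)=\eta(P,x,\varepsilon)$.*

**Proof.** Let $r$ be the prime belonging to $\pi$, and let $Q\in J_i$. The product formula for $(\pi,L_Q(t))$ gives

$$\sum_{p\in\Omega_Q}[\pi/p]=\langle x,L_Q(t_S)\rangle+[L_Q(t)/r].$$

We have $L_Q(t)\equiv\lambda L_Q(P)\pmod r$. By Lemma 1.1.1, the last term is therefore $\varepsilon+\langle x,L_Q(P)\rangle$. This proves the lemma.

Now let $u=c(t)\pi'\pi''$ belong to $\mathrm{Sel}$. Then $\rho_i(c)+\rho(\pi'')=0$. As $Z_i$ is a complement of the image of $\rho_i$, this forces $\pi''=1$ and $\rho_i(c)=0$, so that $c\in\mathcal D_i$.

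By (2) we get $\pi'\in\mathrm{Sel}$, and hence $\theta(\pi')=0$. By Lemma 4.5.1, the images under $\theta$ of the members of the first family are linearly independent. Thus $\pi'=1$, and $u=c(t)$ with $c\in\mathcal D_i$, as required.

The symbols $[q_P/q_Q]$ only enter into $\theta(c(t))$ for $c\in V_i$, which we did not have to compute.

### 4.6. The group $\mathrm{Sel}'$

Let $e\in\mathrm{Sel}'$. By Lemma 3.1.1, its valuation is even outside $S$ and the sets $\Omega_Q$, $Q\in J_i$. Hence

$$e=c_1\,N(t)\prod_{\ell\in\Lambda_i}\ell^{\,m_\ell},\qquad N=\prod_{Q\in J_i}L_Q^{n_Q},$$

where $c_1$ is an $S$-unit and the exponents are 0 or 1. Since $e$ lies in $W'$, the formula

$$f_e\big(x,(y_Q)\big)=\langle x,e\rangle+\sum_{Q\in J_i}n_Qy_Q$$

defines a linear form on $H_i$. By Lemma 3.1.1 (i), $e$ is a square at the primes of $\Omega_P$ for $P\in I_i$. For $u\in U$, the product formula for $(u,e)$ therefore reads

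$$f_e(\theta(u))+\sum_{\ell\in\Lambda_i}m_\ell\,\rho(u)_\ell=0. \tag{3}$$

Apply (3) to the first family, on which $\rho$ vanishes. We find that $f_e$ is zero on $\eta(P,x,\varepsilon)$ for every type, that is,

$$\langle x,\ e\,N(t_S)N(P)\rangle+\varepsilon\deg N=0\qquad\text{whenever } P\in I_i \text{ and } \langle x,\sigma_i(P)\rangle=0 .$$

Hence $\deg N$ is even. As the pairing is non-degenerate, the class of $eN(t_S)N(P)$ in $\mathbf Q_S$ lies in the image of $\Delta_P$, for every $P\in I_i$.

Using one such $P$, we see that $eN(t_S)$ is the class of an $S$-unit $c_0$. Square classes of $S$-units inject into $\mathbf Q_S$, so $c_0N(P)\in\Delta_P$ for all $P\in I_i$. In other words, $c=c_0N$ belongs to $\mathcal D'_i$.

By (2), the class $e'=e\,c(t)=c_0c_1\prod\ell^{\,m_\ell}$ is in $\mathrm{Sel}'$. It is trivial in $\mathbf Q_S$ and its exponents $n_Q$ are zero, so $f_{e'}=0$. Since $\rho$ is surjective, (3) applied to $e'$ shows that all $m_\ell$ vanish. Then $e'$ is an $S$-unit that is trivial in $\mathbf Q_S$, hence a square. Thus $e=c(t)$, and Proposition 4.1.1 is proved.

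## §5. Hasse principle

### 5.1. From local data to rational points

**Theorem 5.1.1.** *Assume Condition (D), and let $(S,t_S)$ be a local datum. Then there exists $t\in\mathbf Q^2$, arbitrarily close to $t_S$, such that all the curves $C_{i,t}$ have rational points.*

**Proof.** Take $t$ as in Proposition 4.1.1. By Condition (D), Lemma 1.3.4 applies to $E_{i,t}$ and $D_i(t)$, for each $i$.

### 5.2. The vertical Brauer–Manin obstruction

Let $X$ be a smooth projective integral variety over $\mathbf Q$, with a morphism $f:X\to\mathbf P^1$ whose generic fibre is $C_1\times\dots\times C_h$. Set $\mathrm{Br}_{\rm vert}(X)=\mathrm{Br}(X)\cap f^*\mathrm{Br}(\mathbf Q(\tau))$, and let $X(\mathbf A)^{\rm vert}$ be the set of adelic points orthogonal to this group. It contains $X(\mathbf Q)$.

**Theorem 5.2.1.** *Assume (a), (b) and Condition (D).*

(i) *The set $f(X(\mathbf Q))$ is dense in $f(X(\mathbf A)^{\rm vert})$. In particular, $X$ has a rational point if and only if $X(\mathbf A)^{\rm vert}\ne\emptyset$.*

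(ii) *If $X(\mathbf A)^{\rm vert}\neq\emptyset$ and $D_i\notin\alpha(T_i)$ for all $i$, then $X(\mathbf Q)$ is Zariski dense in $X$.*

**Proof.** (i) Let $X^0$ be the inverse image of a dense open subset of $\mathbf A^1\setminus\Sigma$ over which the fibres of $f$ are the products of the curves $C_{i,t}$. Let $\mathcal B\subset\mathrm{Br}(X^0)$ be generated by the quaternion algebras $(\delta,L_P(\tau,1))$, for $P\in\Sigma$ and $\delta\in\Delta_P$. Then $\mathcal B\cap\mathrm{Br}(X)$ is a finite subgroup of $\mathrm{Br}_{\rm vert}(X)$.

Let $(M_v)\in X(\mathbf A)^{\rm vert}$, and let $S_0$ be any large set of places. After a small perturbation, all the $M_v$ lie in $X^0$, and the family is still orthogonal to $\mathcal B\cap\mathrm{Br}(X)$. Take $S$ and $(M'_v)$ as in Theorem 1.3.2, and set $t_v=(f(M'_v),1)$. This is a local datum, and (i) follows from Theorem 5.1.1.

(ii) We have $\alpha(T_i)\simeq T_i/\varphi'T'_i$, which has order $2|T_i|/|T'_i|$. Similarly $\alpha'(T'_i)$ has order $2|T'_i|/|T_i|$. Hence

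$$|\alpha(T_i)|\cdot|\alpha'(T'_i)|=4. \tag{4}$$

In the proof of (i), enlarge $S_0$ so that the constants $c_0$ occurring in these groups are $S_0$-units. By Proposition 4.1.1 (i), evaluation at $t$ is injective on the classes $c_0\prod L_P^{n_P}$ with $c_0$ an $S$-unit. Therefore

$$2^{2+\operatorname{rank}E_{i,t}(\mathbf Q)}=|\alpha(E_{i,t}(\mathbf Q))|\cdot|\alpha'(E'_{i,t}(\mathbf Q))|\ge8 .$$

So each $C_{i,t}(\mathbf Q)$ is infinite. This happens for infinitely many fibres of $f$, and (ii) follows.

## §6. Applications and examples

Let $\mathbf T$ be the circle $x^2+y^2=1$. We identify $(x,y)$ with $x+y\sqrt{-1}$, so that $\mathbf T$ is a group. A *cosine* of a field $F$ is the first coordinate of a point of $\mathbf T(F)$. The rational cosines are the values of $(1-m^2)/(1+m^2)$ on $\mathbf P^1(\mathbf Q)$. This parametrization shows that $\mathbf T$ satisfies weak approximation. It also shows that every $(x,y)\in\mathbf T(\mathbf Q)$ has $x,y\in R$ and $x+y\equiv1\pmod{2R}$.

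### 6.1. Sums of cosines

Let $s\ne0,\pm2$. Substituting $x=(1-m^2)/(1+m^2)$ into $1-(s-x)^2$ leads to the curve

$$C(s):\quad w^2=-s(s+2)\,m^4+(4-2s^2)\,m^2+s(2-s).$$

Over a field in which $-1$ is not a square, its smooth projective model has a point if and only if $s$ is a sum of two cosines. It is of the form (1), with

$$D=-s(s+2),\qquad A=4-2s^2,\qquad B=s^2(s^2-4),\qquad B'=16 .$$

Here $E$ is the curve $y^2=x(x-s^2)(x-s^2+4)$. It has the points $\big(s(s\pm2),\,2s(s\pm2)\big)$, whose double is $(s^2,0)$. Hence $s(s+2)$ and $s(s-2)$ are classes of torsion points.

We call $s\in\mathbf Q_v$ *admissible* in the following cases:

- $v=\infty$ and $|s|<2$;
- $v=2$, $s\in\mathbf Z_2$ and $s\not\equiv2\pmod4$;
- $v=p\equiv3\pmod4$ and $s\in\mathbf Z_p$;
- $v=p\equiv1\pmod 4$ and $s$ is arbitrary.

This is an open condition. Note that every $z\in\mathbf Z_2$ is a sum of two admissible elements, either as $0+z$ or as $1+(z-1)$.

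**Lemma 6.1.1.** *If $s\in\mathbf Q_v$ is admissible and $s\ne0,\pm2$, then $C(s)$ has a $\mathbf Q_v$-point.*

**Proof.** At the real place, $s/2$ is a cosine. In $\mathbf Q_2$, the elements $\pm1$ and those of $4\mathbf Z_2$ are cosines, and $s$ is a sum of two of them.

For odd $p$ it suffices to show that $-1\in W_p$, since $-D$ is the class of a torsion point. This is clear if $p\equiv1\pmod4$. If $s\in\mathbf Z_p$, it follows from Lemma 1.2.1 (i) applied to $E'$, because $B'$ is a unit.

**Proposition 6.1.2.** *Let $s_1,\dots,s_h\in\mathbf Q[\tau]$ have degree one, and assume that the sets $s_i^{-1}\{0,2,-2\}$ are pairwise disjoint. Suppose that for every place $v$ there is $\tau_v\in\mathbf Q_v$ for which all the $s_i(\tau_v)$ are admissible. Then there is $\tau\in\mathbf Q$ such that each $s_i(\tau)$ is a sum of two rational cosines.*

**Proof.** Let $a_i$ be the linear form $b\,s_i(a/b)$, and set

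$$D_i=-a_i(a_i+2b),\qquad A_i=4b^2-2a_i^2,\qquad B_i=a_i^2(a_i^2-4b^2).$$

Then $B'_i=16b^4$. Hypotheses (a) and (b) hold, with $I_i=s_i^{-1}\{0,2,-2\}$ and $J_i=\{\infty\}$.

For $P\in I_i$ we have $\Delta_P=1$. Indeed, two of these zeros are simple, and $A_i$ is a square at the third. At $\infty$, the value of $-2A_i$ is a square and that of $D_i$ has class $-1$. So $\Delta_\infty$ is generated by $-1$.

It follows that $\mathcal D'_i=1$, and that $\mathcal D_i$ is generated by $-1$, $a_i(a_i+2b)$ and $a_i(a_i-2b)$. Thus Condition (D) holds.

We may assume that the $\tau_v$ are not in $\Sigma$. Let $S$ be large and set $t_v=(\tau_v,1)$. Condition (L1) holds by Lemma 6.1.1. Condition (L2) only concerns $P=\infty$, and it holds because $L_\infty=b$ takes the value 1 at every $t_v$. Now apply Theorem 5.1.1.

**Theorem 6.1.3.** *Let $n\ge4$. A rational number $z$ is a sum of $n$ rational cosines if and only if $z\in R$ and $|z|\le n$.*

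**Proof.** The conditions are necessary. For the converse, subtracting $\pm1$ repeatedly reduces us to the case $n=4$. The values $z=0,\pm2,\pm4$ are sums of four terms $\pm1$.

For the other values, apply Proposition 6.1.2 to $s_1=\tau$ and $s_2=z-\tau$. We can take $\tau_\infty=z/2$, $\tau_2\in\{0,1\}$, and $\tau_p=0$ for odd $p$.

### 6.2. Sums of unit vectors

**Theorem 6.2.1.** *Let $n\ge13$. A vector $z=(x,y)\in\mathbf Q^2$ is a sum of $n$ elements of $\mathbf T(\mathbf Q)$ if and only if*

$$|z|\le n,\qquad x,y\in R,\qquad x+y\equiv n\pmod{2R}.$$

**Proof.** The conditions are necessary. Assume that they hold. If $|z|=n$, then $z/n\in\mathbf T(\mathbf Q)$ and we are done. So let $|z|<n$.

*Step 1.* We find $u_1,\dots,u_{n-12}\in\mathbf T(\mathbf Q)$ such that $z'=\frac12\big(z-\sum u_j\big)$ satisfies $|z'|<6$, lies in $\mathbf Z_2^2$, and has a coordinate $\not\equiv2\pmod4$. These conditions are open. By weak approximation, it suffices to satisfy the first over $\mathbf R$ and the others over $\mathbf Q_2$.

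Over $\mathbf R$, let each $u_j$ point in the direction of $z-u_1-\dots-u_{j-1}$ (any direction if this is zero). Over $\mathbf Q_2$, the parity condition allows us to choose the $u_j$ among $(1,0)$ and $(0,1)$, with sum $\equiv z\pmod 2$. If both coordinates of $z'$ are $\equiv 2\pmod 4$, we replace $u_1$ by $-u_1$, which makes one of them odd.

We now have $z'\in R^2$, and it remains to write $2z'$ as a sum of 12 unit vectors. This is clear if $z'=0$, so assume that $z'\neq0$.

*Step 2.* We choose $e_1,e_2,e_3\in\mathbf T(\mathbf Q)$ such that the equation

$$s_1e_1+s_2e_2+s_3e_3=z' \tag{5}$$

has a solution in admissible elements at every place.

Call a triple *generic* if $\det(e_i,e_j)\ne0$ and $\det(z'-ce_i-c'e_j,\,e_k)\ne0$ whenever $\{i,j,k\}=\{1,2,3\}$ and $c,c'\in\{0,2,-2\}$. As $z'\ne0$, the generic triples form a dense Zariski open subset of $\mathbf T^3$.

For $v=2,\infty$, let $O_v\subset\mathbf T(\mathbf Q_v)^3$ be the set of triples such that $\det(e_1,e_2)\neq0$ and (5) has an admissible solution. This set is open. Let us show that it is not empty.

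- Over $\mathbf R$, take $e_3=z'/|z'|$, and let $e_1,e_2$ be its rotations by small angles $\pm\gamma$. Then $s_1=s_2=s_3=|z'|/(1+2\cos\gamma)$ is an admissible solution.
- Over $\mathbf Q_2$, suppose for instance that the second coordinate of $z'$ is $\not\equiv2\pmod 4$. Take $e_1=e_3=(1,0)$ and $e_2=(0,1)$, and write the first coordinate as a sum of two admissible elements.

By weak approximation there is a generic rational triple lying in $O_\infty$ and $O_2$. Only finitely many primes $p\equiv3\pmod4$ divide $\det(e_1,e_2)$. Replace $e_3$ by a rational point that is close to $e_3$ at 2 and $\infty$, and close to $\sqrt{-1}\,e_1$ at these primes. The new triple is generic, and still lies in $O_\infty$ and $O_2$. It spans $\mathbf Z_p^2$ for every $p\equiv3\pmod 4$, so (5) has admissible solutions at all places.

*Step 3.* The solutions of (5) form an affine line $(s_1(\tau),s_2(\tau),s_3(\tau))$ defined over $\mathbf Q$. Since the triple is generic, each $s_i$ has degree one, and the sets $s_i^{-1}\{0,2,-2\}$ are pairwise disjoint.

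By Proposition 6.1.2, equation (5) has a rational solution with $2s_i=\mu_i+\bar\mu_i+\nu_i+\bar\nu_i$ for some $\mu_i,\nu_i\in\mathbf T(\mathbf Q)$. Then

$$2z'=\sum_{i=1}^3\big(\mu_ie_i+\bar\mu_ie_i+\nu_ie_i+\bar\nu_ie_i\big)$$

is a sum of 12 elements of $\mathbf T(\mathbf Q)$. This proves the theorem.

The *unit distance graph* of $\mathbf Q^2$ joins two points when their Euclidean distance is 1. It is bipartite, as Woodall [Wo 73] observed, and the component of the origin is $R^2$. For $z=(x,y)\in R^2$, let $n(z)$ be the least integer $n\ge|z|$ with $n\equiv x+y\pmod{2R}$.

**Corollary 6.2.2.** *Let $z\in R^2$. If $|z|>12$, then the distance from $0$ to $z$ in the graph is $n(z)$. Otherwise it is at most 14. In particular, each component of the graph is quasi-isometric to the Euclidean plane.*

**Proof.** The conditions of Theorem 6.2.1 are necessary for every $n$, so the distance is at least $n(z)$. They are sufficient for $n\ge13$, which gives the upper bounds. The components are translates of $R^2$, which is dense in the plane.

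### 6.3. A family of K3 surfaces

Set

$$F=1386(\tau^2-1)(\tau^2-18^2),\qquad G=2541(\tau^2-6^2)(\tau^2-17^2).$$

Then $G-F=1155(\tau^2-10^2)(\tau^2-15^2)$, and $F=G=-5544^2$ at $\tau=\pm10,\pm15$. For a squarefree integer $d$, let $X_d$ be the relatively minimal smooth model of the pencil

$$w^2=d\,(m^2+F(\tau))(m^2+G(\tau)).$$

It has $D=d$, $A=d(F+G)$, $B=d^2FG$ and $B'=d^2(G-F)^2$. Over $\overline{\mathbf Q}$ it has a section and twelve singular fibres of type $\mathrm I_2$, so $X_d$ is a K3 surface.

**Proposition 6.3.1.** *Suppose that $d$ has a prime factor other than $2,3,7,11$. If $X_d(\mathbf A)^{\rm vert}\neq\emptyset$, then $X_d(\mathbf Q)$ is Zariski dense.*

**Proof.** We have $I=\{\pm1,\pm18,\pm6,\pm17\}$ and $J=\{\pm10,\pm15\}$. The group $\Delta_P$ is trivial for $P\in I$, and generated by $d$ for $P\in J$. By (4), the group $\alpha(T)$ is generated by $-dF$ and $-dG$, so it does not contain $d$. By Theorem 5.2.1, it remains to verify Condition (D).

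The square classes of $\tau-P$ for $P\in I$ are as follows.

| $P$ | $1$ | $-1$ | $18$ | $-18$ | $6$ | $-6$ | $17$ | $-17$ |
|---|---|---|---|---|---|---|---|---|
| $\tau=10$ | $1$ | $11$ | $-2$ | $7$ | $1$ | $1$ | $-7$ | $3$ |
| $\tau=-10$ | $-11$ | $-1$ | $-7$ | $2$ | $-1$ | $-1$ | $-3$ | $7$ |
| $\tau=15$ | $14$ | $1$ | $-3$ | $33$ | $1$ | $21$ | $-2$ | $2$ |

Let $c=c_0\prod(\tau-P)^{n_P}$ belong to $\mathcal D$. By the hypothesis on $d$, the classes $c(10)$, $c(-10)$ and $c(15)$ are equal. The first two rows give $n_P=n_{-P}$ for all $P$. The first and third rows then show that $154^{\,n_1+n_{18}}\,21^{\,n_6+n_{17}}$ is a square.

Hence $c$ is a constant times an element of the group generated by $-F$ and $-G$. These two take square values on $J$, so the constant is $1$ or $d$. Thus $\mathcal D$ is generated by $d$ and $\alpha(T)$.

The square classes of $\tau-Q$ for $Q\in J$ are as follows.

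| $Q$ | $10$ | $-10$ | $15$ | $-15$ |
|---|---|---|---|---|
| $\tau=6$ | $-1$ | $1$ | $-1$ | $21$ |
| $\tau=-6$ | $-1$ | $1$ | $-21$ | $1$ |
| $\tau=1$ | $-1$ | $11$ | $-14$ | $1$ |

Let $c=c_0\prod(\tau-Q)^{n_Q}$ belong to $\mathcal D'$. The first two rows give $n_{15}=n_{-15}$, and then $n_{10}=n_{-10}$ because the degree is even. By the first and third rows, $11^{\,n_{10}}6^{\,n_{15}}$ is a square. Hence $c$ is a constant, and this constant is a square. So $\mathcal D'=1$, and Condition (D) holds.

## Bibliography

[ABHS 25] L. Alpöge, M. Bhargava, W. Ho and A. Shnidman, Rank stability in quadratic extensions and Hilbert's tenth problem for the ring of integers of a number field, arXiv:2501.18774.

[BS 01] A. O. Bender and P. Swinnerton-Dyer, Solubility of certain pencils of curves of genus 1, and of the intersection of two quadrics in $\mathbf P^4$, *Proc. London Math. Soc.* **83** (2001), 299–329.

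[BMS 14] T. D. Browning, L. Matthiesen and A. N. Skorobogatov, Rational points on pencils of conics and quadrics with many degenerate fibres, *Ann. of Math.* **180** (2014), 381–402.

[Ca 62] J. W. S. Cassels, Arithmetic on curves of genus 1, IV, *J. reine angew. Math.* **211** (1962), 95–112.

[Ca 65] J. W. S. Cassels, Arithmetic on curves of genus 1, VIII, *J. reine angew. Math.* **217** (1965), 180–199.

[CT 01] J.-L. Colliot-Thélène, Hasse principle for pencils of curves of genus one whose Jacobians have a rational 2-division point, in *Rational points on algebraic varieties*, Progr. Math. **199**, Birkhäuser, 2001, 117–161.

[CSS 98] J.-L. Colliot-Thélène, A. N. Skorobogatov and P. Swinnerton-Dyer, Hasse principle for pencils of curves of genus one whose Jacobians have rational 2-division points, *Invent. Math.* **134** (1998), 579–650.

[GT 10] B. Green and T. Tao, Linear equations in primes, *Ann. of Math.* **171** (2010), 1753–1850.

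[GT 12] B. Green and T. Tao, The Möbius function is strongly orthogonal to nilsequences, *Ann. of Math.* **175** (2012), 541–566.

[GTZ 12] B. Green, T. Tao and T. Ziegler, An inverse theorem for the Gowers $U^{s+1}[N]$-norm, *Ann. of Math.* **176** (2012), 1231–1372.

[H 94] D. Harari, Méthode des fibrations et obstruction de Manin, *Duke Math. J.* **75** (1994), 221–260.

[Hz 19] Y. Harpaz, Integral points on log K3 surfaces, *J. Eur. Math. Soc.* **21** (2019), 627–664.

[HSW 14] Y. Harpaz, A. N. Skorobogatov and O. Wittenberg, The Hardy–Littlewood conjecture and rational points, *Compos. Math.* **150** (2014), 2095–2111.

[IL 20] B.-H. Im and M. Larsen, Waring's problem for rational functions in one variable, *Q. J. Math.* **71** (2020), 439–449.

[KP 24] P. Koymans and C. Pagano, Hilbert's tenth problem via additive combinatorics, arXiv:2412.01768.

[OAI 26a] OpenAI, A pointwise 2-converse for elliptic curves with rational two-torsion, preprint (2026), github.com/openai/math.

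[OAI 26b] OpenAI, Hilbert's tenth problem over the rational numbers, preprint (2026), github.com/openai/math.

[Si 09] J. H. Silverman, *The arithmetic of elliptic curves*, second edition, Graduate Texts in Mathematics **106**, Springer, 2009.

[SS 05] A. N. Skorobogatov and P. Swinnerton-Dyer, 2-descent on elliptic curves and rational points on certain Kummer surfaces, *Adv. Math.* **198** (2005), 448–483.

[SD 95] P. Swinnerton-Dyer, Rational points on certain intersections of two quadrics, in *Abelian varieties (Egloffstein, 1993)*, de Gruyter, 1995, 273–292.

[W 07] O. Wittenberg, *Intersections de deux quadriques et pinceaux de courbes de genre 1*, Lecture Notes in Mathematics **1901**, Springer, 2007.

[Wo 73] D. R. Woodall, Distances realized by sets covering the plane, *J. Combin. Theory Ser. A* **14** (1973), 187–200.
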